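# Exponential localization of reinforced walks and the $\mathbb H^{2|2}$ model in two dimensions at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\mathbb H^{2|2}$ sigma model on $\mathbb Z^2$ has exponentially decaying correlations at every inverse temperature $W$. For all constant initial weights, the vertex-reinforced jump process and the linearly edge-reinforced random walk on $\mathbb Z^2$ are positive recurrent and exponentially localized. For large $W$, the localization length of the mixing field lies between $e^{cW}$ and $e^{CW}$. The localization proof applies to every graph of quadratic growth. We also prove transience at weak reinforcement on every graph whose resistances to infinity are bounded. Consequently, on a quasi-transitive graph the reinforced walks have a recurrence/transience transition if and only if simple random walk is transient.

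## 1. Introduction

Let $G=(V,E)$ be a connected, locally finite graph with graph distance $d$ and edge weights $W_e>0$. The *vertex-reinforced jump process* (VRJP) jumps from $x$ to $y$ at rate $W_{xy}(1+\text{time spent at }y)$. The *edge-reinforced random walk* (ERRW) of Coppersmith and Diaconis chooses an incident edge $e$ with probability proportional to $W_e$ plus the number of earlier crossings of $e$.

Both processes, and Zirnbauer's $\mathbb H^{2|2}$ model [Z], are governed by one random field. For finite $G$ and a root $o$, it is the field $u\in\mathbb R^V$ with $u_o=0$ and law

$$
P_o(du)=e^{-\sum_{xy\in E}W_{xy}(\cosh(u_x-u_y)-1)}\,\Delta(u)^{1/2}\prod_{x\ne o}\frac{e^{-u_x}\,du_x}{\sqrt{2\pi}}. \tag{1}
$$

Here $\Delta(u)=\sum_T\prod_{e\in T}c_e$ is a sum over spanning trees, and the *conductances* are $c_{xy}=W_{xy}e^{u_x+u_y}$. Our main object is

$$
M(x,y)=E_x\big[e^{u_y/2}\big].
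$$

### Previous results

On trees, the phase transition is understood in detail; see Poudevigne and Wildemann [PW] and the references there. On bounded-degree graphs, exponential decay and positive recurrence hold for small weights [DS, ST, ACK]. For all weights, they were known on the line and on strips [DS, DMR]. Transience for large weights is known on $\mathbb Z^d$, $d\ge3$ [DSZ, ST, DST], and on non-amenable graphs [ACK].

On $\mathbb Z^2$ with large constant weight $W$, the best known estimate was the power law

$$
M(0,x)\le C|x|^{-c/W}
$$

of Kozma and Peled [KP]. Sabot [S] independently proved power-law decay, and Merkl and Rolles [MR] had done so for the ERRW. Recurrence is known [SZ, S, KP, P]; see also [BHS].

Kozma and Peled leave open whether the true decay at large $W$ is a power law, giving a Kosterlitz–Thouless transition, or is always exponential. This is the $\mathbb H^{2|2}$ version of the mass gap problem. Recent preprints treat the analogous problems for the $O(n)$ and Anderson models [O, DHY]. We do not use them.

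### Results

Say that $G$ has *quadratic growth with constant $D\ge1$* if every ball of integer radius $r\ge1$ contains at most $Dr^2$ edges. This property passes to connected subgraphs. It holds for $\mathbb Z^2$ with $D=4$, and also for slabs and finite-range planar lattices.

**Theorem 1 (exponential decay).** There is an absolute constant $C$ with the following property. Let $G$ be finite and connected, of quadratic growth with constant $D$. Let the weights be positive and independent, possibly deterministic, with means at most $W$, where $W\ge1$. Then

$$
\mathbb E\,M(x,y)\le e^{1-d(x,y)/\xi},\qquad \xi=e^{CDW}.
$$

**Theorem 2 (reinforced walks).** Let $G$ be infinite, of quadratic growth, with deterministic weights $0<W_e\le W$, where $W\geq 1$. Let $X$ be the ERRW or the jump chain of the VRJP, started at $o$. Then $X$ is a mixture of positive recurrent reversible Markov chains whose conductances satisfy

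$$
\mathbb E\,c_{xy}^{1/5}\le e\,W^{1/5}\exp\Big(-\frac{2(d(o,x)+d(o,y))}{5\xi}\Big).
$$

Moreover, $\sup_n\mathbb P(d(o,X_n)\ge r)$ decays exponentially in $r$, and $d(o,X_n)=O(\log n)$ almost surely.

**Theorem 3 (mass gap).** In the setting of Theorem 1 with deterministic weights, the two-point function of the $\mathbb H^{2|2}$ model with magnetic field $h>0$ satisfies

$$
0\le\langle y_iy_j\rangle_{h}\le h^{-1}M(i,j)\le h^{-1}e^{1-d(i,j)/\xi}\qquad(i\ne j).
$$

The rate is uniform in $h$ and in the volume. The prefactor $h^{-1}$ is the natural one, in view of the sum rule $\sum_j\langle y_iy_j\rangle_h=h^{-1}$.

The next theorem gives converses. On $\mathbb Z^2$ with constant weight $W$, let $M_\infty(x)$ be the increasing limit of $M(0,x)$ over boxes. Define the localization length by

$$
\frac1{\xi(W)}=\liminf_{x\to\infty}\frac{-\log M_\infty(x)}{|x|_1}.
$$

**Theorem 4.**

(a) There are absolute constants $c,C>0$ such that $e^{cW}\le\xi(W)\le e^{CW}$ for all large $W$.

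(b) Suppose that, with unit conductances, every vertex of $G$ has effective resistance to infinity at most $R_*<\infty$. With constant weight $W$, the VRJP is almost surely transient if $W>3R_*$. The ERRW is almost surely transient if $W>2+6R_*$.

**Corollary 5.** Let $G$ be infinite and quasi-transitive, with constant weight $W$. If simple random walk on $G$ is recurrent, both reinforced walks are exponentially localized for every $W$. Otherwise, both are transient for large $W$.

Indeed, a recurrent quasi-transitive graph has quadratic growth by Varopoulos's theorem [Wo, Theorem 5.13], and a transient one has $R_*<\infty$. Since both walks are recurrent for small $W$ [ST, ACK], this determines the quasi-transitive graphs on which they have a transition.

### Idea of the proof

We show that $M$ behaves like a connection probability in percolation. It satisfies a union bound and a separation inequality. It also satisfies an exact analogue of Russo's formula, in which the indicator that $e$ is pivotal is replaced by $\theta_e^2$. Here $\theta$ is the unit electrical current in the random conductances.

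If $M$ is small at some scale, then most conductances in an annulus of that scale are small. Either the annulus conducts poorly, or its current is concentrated on a small fraction of the edges. In two dimensions, such concentration makes $\sum_e\theta_e^2$ large. A slight decrease of $W$ then makes the annulus conduct poorly anyway. Decay therefore accelerates from scale to scale until a finite-size criterion applies.

## 2. Preliminaries

Until Section 7, all graphs are finite and connected. Identifying vertices may create parallel edges, and then $W_{xy}$ denotes their total weight. Loops are discarded. We use standard facts about electrical networks [LP], and write $R(x,y)$ for the effective resistance in the conductances $c$.

### Quoted facts

**(F1)** [ST] The measure (1) is a probability measure. The jump chain of the VRJP started at $o$ is the random walk in the conductances $c$, averaged over $P_o$. The ERRW with weights $W_e$ is the jump chain of the VRJP with independent $\mathrm{Gamma}(W_e,1)$ weights.

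**(F2)** [STZ] There is a random potential $q\in(0,\infty)^V$ such that $H=\operatorname{diag}(q)-(W_{xy})$ is positive definite and, for $\lambda\geq 0$,

$$
\mathbb E\,e^{-\frac12\sum_x\lambda_xq_x}
=\prod_x(1+\lambda_x)^{-1/2}\prod_{xy\in E}e^{-W_{xy}\left(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1\right)}. \tag{2}
$$

For each $o$, the field defined by $e^{u_x}=H^{-1}(o,x)/H^{-1}(o,o)$ has law $P_o$.

**(F3)** [SZ, Lemma 5; LW] Let $S\subset V$ and $U=V\setminus S$. Given $q_U$, the Schur complement $H_{SS}-H_{SU}H_{UU}^{-1}H_{US}$ has the law of the matrix in (F2) on $S$, with weights

$$
W^S_{xy}=W_{xy}+(W_{SU}H_{UU}^{-1}W_{US})(x,y),\qquad x\ne y.
$$

Two consequences will be used repeatedly. First, by (2), the law of $q_U$ does not change if we alter edges inside $S$ or identify vertices of $S$. Second, if $F(u)$ is invariant under adding a constant to $u$, then (1) gives

$$
E_b[F]=E_a[e^{u_b}F]. \tag{3}
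$$

In particular, $E_ae^{u_b}=1$ and $M(a,b)=M(b,a)\le1$.

### A single edge

On one edge of weight $K$, the value of $e^u$ at the non-root vertex is an inverse Gaussian variable $Z_K$ with density

$$
p_K(z)=\sqrt{\frac K{2\pi}}\,z^{-3/2}e^{-K(z-1)^2/(2z)}.
$$

The density of $1/Z_K$ is $zp_K(z)$, and the standard moments are

$$
\mathbb EZ_K=1,\qquad \mathbb EZ_K^{-1}=\mathbb EZ_K^2=1+\frac1K,\qquad \mathbb EZ_K^{-2}=1+\frac3K+\frac3{K^2}. \tag{4}
$$

Let $\mathcal N$ be a standard Gaussian variable. The substitution $s=\sqrt K(z^{1/2}-z^{-1/2})$ shows that $2K(\cosh\log Z_K-1)$ has the law of $\mathcal N^2$. As in [PW], it also gives

$$
\mu(K):=\mathbb E\sqrt{Z_K}=\mathbb E\sqrt{\frac{4K}{4K+\mathcal N^2}}.
$$

Thus $\mu$ is increasing and concave with $\mu(0)=0$, and hence subadditive. Using $\mathbb P(|\mathcal N|\ge1)>0.3$ and $1-\sqrt y\ge(1-y)/2$, we obtain

$$
1-\mu(K)\ge\frac1{30(1+K)}. \tag{5}
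$$

### Two terminals

For disjoint nonempty sets $A,B\subset V$, define the *effective weight*

$$
w(A,B)=\sum_{x_0,\dots,x_k}\frac{W_{x_0x_1}\cdots W_{x_{k-1}x_k}}{q_{x_1}\cdots q_{x_{k-1}}}. \tag{6}
$$

The sum runs over walks from $A$ to $B$ whose interior vertices avoid $A\cup B$. It converges because it comes from the Neumann series of a positive definite matrix with nonpositive off-diagonal entries. For single vertices, $w(i,j)=W^{\{i,j\}}_{ij}\ge W_{ij}$.

Fix $i\ne j$ and put $U=V\setminus\{i,j\}$. Let $f_i,f_j\ge0$ solve $Hf=0$ on $U$, with values $(1,0)$ and $(0,1)$ respectively at $(i,j)$. These functions and $w(i,j)=\sum_yW_{iy}f_j(y)$ are determined by $q_U$.

The following lemma is essentially known; compare [PW, §5.2].

**Lemma 6.**

(a) Under $P_i$, we have $e^u=f_i+Zf_j$. Given $q_U$, the variable $Z$ has the law of $Z_K$ with $K=w(i,j)$.

(b) The function $f_i+f_j$ has the law of $e^u$ on the graph with $i,j$ identified, rooted at the identified vertex.

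(c) Under $P_i$, the function $v=Zf_j/e^u$ is the voltage with $v(i)=0$ and $v(j)=1$. Moreover, $R(i,j)=1/(w(i,j)Z)$.

(d) Under every $P_a$, the variable $2w(i,j)(\cosh(u_i-u_j)-1)$ has the law of $\mathcal N^2$.

*Proof.* By (F2), $e^u$ solves $He^u=0$ away from the root. Together with (F3) for $S=\{i,j\}$, this proves (a). It also proves (b), because the identification preserves the law of $q_U$.

For $x\in U$,

$$
\sum_yc_{xy}(v(y)-v(x))=Ze^{u_x}\sum_yW_{xy}f_j(y)-Zf_j(x)\sum_yW_{xy}e^{u_y}=0.
$$

The total current is $\sum_yc_{iy}v(y)=Zw(i,j)$, which proves (c). In particular, $w(i,j)=e^{-u_i-u_j}/R(i,j)$ is a shift-invariant function of $u$. This defines it under every $P_a$.

By (3), changing the root from $i$ to $a$ tilts the law by $f_i(a)+Zf_j(a)$. The conditional law of $Z$ becomes a mixture of the laws of $Z_K$ and $1/Z_K$, which proves (d). ∎

For $e=ij$, write $\nabla_eu=u_j-u_i$. Part (d) implies

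$$
E_a\cosh^2(\nabla_eu)\le\mathbb E(1+\mathcal N^2/2)^2<3\qquad\text{if }W_e\ge1. \tag{7}
$$

### Cut vertices

Suppose $G$ is the union of two connected graphs $G_1,G_2$ that share only the vertex $s$. The density (1) with root $s$ then factorizes. By (3), for $a\in G_1$ and $b\in G_2$,

$$
M_G(a,b)=E_s\big[e^{(u_a+u_b)/2}\big]=M_{G_1}(a,s)\,M_{G_2}(s,b). \tag{8}
$$

## 3. A Russo formula

Poudevigne [P] proved that $M$ is increasing in the weights. We need the exact derivative. Put

$$
g(s)=\int_0^\infty t\,e^{-st-t^2/2}\,dt,\qquad M_p(a,b)=E_a[e^{pu_b}].
$$

**Proposition 7.** Let $\theta$ be the unit current from $a$ to $b$ in the conductances $c$. For an edge $e=ij$, write $K=w(i,j)$. For every real $p$,

$$
\frac{\partial M_p(a,b)}{\partial W_e}
=\frac{2p(1-p)}{W_e^2}\,E_a\Big[e^{pu_b}\,\theta_e^2\,K\,g\big(2\sqrt K\cosh(\tfrac12\nabla_eu)\big)\Big]. \tag{9}
$$

The function $M=M_{1/2}$ is increasing and concave in each weight separately. If $W_e\ge1$, then

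$$
\frac{\partial M(a,b)}{\partial W_e}\ge\frac1{14W_e^2}\,E_a\Big[e^{u_b/2}\frac{\theta_e^2}{\cosh\nabla_eu}\Big]. \tag{10}
$$

*Proof.* **Step 1: one edge.** Let $\Phi$ be the standard Gaussian distribution function. For $y>0$, put $s_\pm=\sqrt{K/y}\,(y\pm1)$, so that $e^{2K}\Phi'(s_+)=\Phi'(s_-)$. We claim that

$$
\mathbb E(y-Z_K)_+=(y-1)\Phi(s_-)+(y+1)e^{2K}\Phi(-s_+).
$$

Indeed, the first $y$-derivative of the right side is $\Phi(s_-)+e^{2K}\Phi(-s_+)$, and the second is $p_K(y)$. Both the right side and its first derivative vanish as $y\downarrow0$.

Differentiate in $K$ and use $g(s)=1-s\Phi(-s)/\Phi'(s)$. This gives

$$
k_K(y):=-\partial_K\mathbb E(y-Z_K)_+
=2\sqrt{\frac yK}\,\Phi'(s_-)\,g(s_+)
=\frac{2y^2}K\,g(s_+)\,p_K(y). \tag{11}
$$

The middle expression shows that $k_K(y)$ is positive and decreasing in $K$.

For a convex or concave $C^2$ function $\varphi$, Taylor's formula at $1$ and $\mathbb EZ_K=1$ give

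$$
\mathbb E\varphi(Z_K)=\varphi(1)+\int_0^\infty\varphi''(y)\big[\mathbb E(y-Z_K)_+-(y-1)_+\big]\,dy. \tag{12}
$$

**Step 2: reduction to one edge.** Change the root to $i$. By (3) and Lemma 6(a),

$$
M_p(a,b)=\mathbb E\varphi(Z),\qquad
\varphi(z)=\big(f_i(a)+zf_j(a)\big)^{1-p}\big(f_i(b)+zf_j(b)\big)^p. \tag{13}
$$

Write $K=W_e+w'$. The joint law of $(f_i,f_j,w')$ does not depend on $W_e$. With $v_z=zf_j/(f_i+zf_j)$, direct differentiation gives

$$
z^2\varphi''(z)=-p(1-p)\,\varphi(z)\,(v_z(a)-v_z(b))^2.
$$

In particular, $\varphi''$ has constant sign. By (12) and Tonelli's theorem, raising $W_e$ from $t_1$ to $t_2$ changes $M_p$ by

$$
-\int_{t_1}^{t_2}\mathbb E\int_0^\infty\varphi''(y)\,k_{t+w'}(y)\,dy\,dt. \tag{14}
$$

The integrand in $t$ is monotone. It is therefore finite for $t>0$, and continuous by dominated convergence. For $p=1/2$ it is nonnegative and decreasing, which proves monotonicity and concavity. By (11),

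$$
\frac{\partial M_p}{\partial W_e}
=2p(1-p)\,\mathbb E\Big[\varphi(Z)\,\frac{(v(a)-v(b))^2}{K}\,g\big(\sqrt{K/Z}\,(Z+1)\big)\Big].
$$

**Step 3: reciprocity.** The voltage between $a$ and $b$ caused by a unit current from $i$ to $j$ equals the voltage between $i$ and $j$ caused by a unit current from $a$ to $b$. By Lemma 6(c), this says

$$
\frac{|v(a)-v(b)|}{KZ}=\frac{|\theta_e|}{W_eZ}.
$$

Substituting and changing the root back to $a$ proves (9).

Finally, integration by parts gives

$$
0\le\int_0^\infty t^3e^{-st-t^2/2}\,dt=(s^2+3)g(s)-1.
$$

For $s^2=2K(1+\cosh\nabla_eu)$ and $K\ge W_e\geq 1$, it follows that

$$
Kg(s)\ge\frac1{2+2\cosh\nabla_eu+3/K}\ge\frac1{7\cosh\nabla_eu}.
$$

This proves (10). ∎

Formula (14) also holds with $t_1=0$ when $G-e$ is connected. Attaching pendant trees does not change $M_p$, by the factorization at cut vertices. Hence **passing to a connected subgraph decreases $M$ and increases $M_{-2}$**.

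## 4. Percolation-type inequalities

For disjoint nonempty sets $A,B$, let $M(A,B)$ be the value of $M(a,b)$ after $A$ and $B$ are contracted to vertices $a$ and $b$. Put $M(A,\emptyset)=0$.

The contraction preserves the law of $q$ outside $A\cup B$. Lemma 6(a) therefore gives

$$
M(A,B)=\mathbb E\,\mu(w(A,B)), \tag{15}
$$

with one potential $q$ on $G$ serving for all pairs $A,B$.

**Lemma 8.**

(a) Identifying two vertices, other than the pair $a,b$, increases $M(a,b)$. In particular, $M(A,B)$ is increasing in $A$ and $B$.

(b) $M(A,B)\le\sum_{x\in A}M(x,B)$.

(c) If $S$ is disjoint from $A\cup B$ and meets every path from $A$ to $B$, then $M(A,B)\le M(A,S)\,M(S,B)$.

*Proof.* Formula (13) holds for any pair $i\ne j$. For $p=1/2$, Jensen's inequality gives $\mathbb E\varphi(Z)\le\mathbb E\varphi(1)$. By Lemma 6(b) and (3), the right side is $M(a,b)$ after identifying $i$ and $j$. This proves (a).

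By (6), $w(A,B)\le\sum_{x\in A}w(x,B)$. Part (b) follows from (15), since $\mu$ is increasing and subadditive.

For (c), contract $S$ using (a). It becomes a cut vertex, so (8) applies. Each factor depends only on its own side of the cut vertex, so the factors are $M(A,S)$ and $M(S,B)$. ∎

## 5. The annulus estimate

In this section and the next, a subscript $W$ or $t$ on $M$ indicates that all edges of $G$ have that weight. Define

$$
B(x,r)=\{y:d(x,y)\le r\},\qquad O(x,r)=\{y:d(x,y)\ge r\},
$$

$$
m_W(r)=\max_xM_W(x,O(x,r)).
$$

The function $m_W(r)$ is at most $1$, increasing in $W$, and decreasing in $r$.

**Proposition 9.** Let $r,\ell\ge1$ be integers. Put $A=B(x,r)$ and $B=O(x,r+3\ell)$, and assume $B\ne\emptyset$. Suppose $B(x,r+2\ell)$ contains at most $N$ edges. Let $1\le W<W'\le2W$ and $m=m_{W'}(\ell)$. Then

$$
M_W(A,B)\le1-\sigma,\qquad
\sigma=10^{-5}\min\Big\{1,\ \Big(\frac1W-\frac1{W'}\Big)\frac{\ell^2}{Nm^{1/4}}\Big\}.
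$$

*Proof.* Suppose instead that $M_W(A,B)>1-\sigma$. Fix $t\in[W,W']$, so that also $M_t(A,B)>1-\sigma$.

Contract $A,B$ to $a,b$ and work under $P_a$ with weight $t$. As in Lemma 6, write

$$
e^u=f_a+Zf_b,\qquad w=w(a,b),\qquad \psi=f_a+f_b.
$$

Let $\theta$ be the unit current from $a$ to $b$.

Let $E_0$ consist of the edges joining the spheres of radii $k$ and $k+1$ about $x$, for $r+\ell\le k<r+2\ell$. These edges form $\ell$ disjoint cutsets. Therefore

$$
|E_0|\le N,\qquad \sum_{e\in E_0}|\theta_e|\ge\ell. \tag{16}
$$

**Step 1: the current has small energy.** By (5) and (15), $\mathbb E(1+w)^{-1}\le30\sigma$. So, with probability at least $3/4$,

$$
w\ge\frac1{120\sigma}-1\ge\frac1{240\sigma}.
$$

Also, $\mathbb E(\sqrt Z-1)^2=2(1-M_t(A,B))\le2\sigma$. Hence $1/4\le Z\le4$ with probability at least $1-8\sigma$.

Let $\Omega_1$ be the event that both bounds hold. On $\Omega_1$, Lemma 6(c) gives

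$$
\sum_e\frac{\theta_e^2}{c_e}=R(a,b)=\frac1{wZ}\le960\sigma. \tag{17}
$$

**Step 2: high edges are rare.** An endpoint $i$ of an edge in $E_0$ has distance at least $\ell$ from $A\cup B$. By Lemmas 6(b) and 8(a),

$$
\mathbb E\sqrt{\psi(i)}=M_t(i,A\cup B)\le m.
$$

Call $e=ij\in E_0$ *high* if $\max(\psi(i),\psi(j))>m$, and *low* otherwise. By Markov's inequality, each edge is high with probability at most $2\sqrt m$. By (7) and Cauchy–Schwarz,

$$
\mathbb E\sum_{e\text{ high}}\cosh\nabla_eu\le\sqrt6\,Nm^{1/4}.
$$

Thus the event $\Omega_2$ that this sum is at most $10Nm^{1/4}$ has probability at least $3/4$. In particular,

$$
\mathbb P(\Omega_1\cap\Omega_2)\ge\tfrac12-8\sigma\ge\tfrac13.
$$

**Step 3: the current must use high edges.** On $\Omega_1$ we have $e^u\le4\psi$. Every low edge therefore has $c_e\le16tm^2$. By (17) and Cauchy–Schwarz,

$$
\Big(\sum_{e\text{ low}}|\theta_e|\Big)^2\le15360\,\sigma\,t\,m^2N\le\frac{\ell^2}4.
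$$

The last inequality uses the definition of $\sigma$, together with $m\le1$ and $t(1/W-1/W')\le1$.

By (16), $\sum_{e\text{ high}}|\theta_e|\ge\ell/2$. On $\Omega_1\cap\Omega_2$, another application of Cauchy–Schwarz gives

$$
\sum_{e\text{ high}}\frac{\theta_e^2}{\cosh\nabla_eu}\ge\frac{\ell^2}{40Nm^{1/4}}.
$$

**Step 4: integration.** On the same event, $e^{u_b/2}=\sqrt Z\ge1/2$. Summing (10) over all edges yields

$$
\frac d{dt}M_t(A,B)\ge\frac1{14t^2}\cdot\frac13\cdot\frac12\cdot\frac{\ell^2}{40Nm^{1/4}}
=\frac{\ell^2}{3360\,t^2Nm^{1/4}}.
$$

Integrating over $[W,W']$ gives $M_{W'}(A,B)\ge M_W(A,B)+\sigma>1$. This is a contradiction. ∎

## 6. Proof of Theorem 1

By Proposition 7, we may apply Jensen's inequality to one weight at a time and then use monotonicity. This gives $\mathbb EM(x,y)\le M_W(x,y)$. It therefore suffices to treat constant weights.

**A recursion.** Apply Lemma 8(c) to the sphere of radius $r$ about $x$, and then apply Lemma 8(a). We obtain

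$$
M(x,O(x,r+3\ell))\le M(x,O(x,r))\;M\big(B(x,r),O(x,r+3\ell)\big). \tag{18}
$$

Let $n\ge21$ and $\ell=2^{n-21}$. Between radii $2^n$ and $2^{n+1}$ there are $2^{19}$ consecutive annuli of width $3\ell$. If $O(x,2^{n+1})\neq\emptyset$, Proposition 9 applies to each of them with

$$
N=D\,4^{n+1}=2^{44}D\ell^2.
$$

Iterate (18), and note that $2^{19}\cdot10^{-5}>4$. For any $1\le t<t'\le2t$, this gives

$$
m_t(2^{n+1})\le m_t(2^n)\exp\Big(-\min\Big\{3,\ \frac{c_1\,(1/t-1/t')}{D\,m_{t'}(2^{n-21})^{1/4}}\Big\}\Big), \tag{19}
$$

where $c_1=2^{-42}$. If the denominator vanishes, then so does the left side.

**Acceleration.** For $j\geq 0$, put

$$
t_j=\frac W{1-2^{-j-1}},\qquad \delta_j=\frac{c_12^{j-2}}{DW}.
$$

Then $t_j$ decreases from $2W$ to $W$, and $1/t_{j+1}-1/t_j=2^{-j-2}/W$. Define

$$
n_0=0,\qquad n_{j+1}=n_j+23+\lceil6/\delta_j\rceil.
$$

We claim that

$$
m_{t_j}(2^{n_j})\le256^{-j}. \tag{20}
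$$

This is clear for $j=0$. If it holds for $j$, then (19) gives

$$
m_{t_{j+1}}(2^{n+1})\le e^{-\min(3,\delta_j)}\,m_{t_{j+1}}(2^n)\qquad(n\ge n_j+21). \tag{21}
$$

By monotonicity, $m_{t_{j+1}}(2^{n_j+21})\le256^{-j}$. Applying (21) a total of $2+\lceil6/\delta_j\rceil$ times gains a factor $e^{-6}<1/256$. This proves (20), and hence (21), for every $j$.

Let $J$ be the first index with $\delta_J\ge3$, and put $n_*=n_J+21$. We have $J=O(1+\log(DW))$ and $\sum_j6/\delta_j=48DW/c_1$. Hence $n_*\le C'DW$ for an absolute constant $C'$. By (21) with $j=J$,

$$
m_W(2^n)\le m_{t_{J+1}}(2^n)\le e^{-3(n-n_*)}\qquad(n\ge n_*).
$$

Take $n=2n_*+\lceil\log D\rceil+1$ and $L=2^n$. Since $3-\log4>3/2$,

$$
DL^2\,m_W(L)\le e^{-1},\qquad L\le e^{CDW}. \tag{22}
$$

**The finite-size criterion.** We finish with the classical Hammersley–Simon–Lieb iteration. Suppose $d(x,y)>L$, and let $S$ be the sphere of radius $L$ about $x$. Then $|S|\le DL^2$. By Lemma 8 and (22),

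$$
M_W(x,y)\le M_W(x,S)\sum_{z\in S}M_W(z,y)\le e^{-1}\max_{z\in S}M_W(z,y).
$$

By induction, $M_W(x,y)\le e^{-k}$ whenever $d(x,y)>kL$. Therefore $M_W(x,y)\le e^{1-d(x,y)/L}$. ∎

## 7. The walks and the sigma model

### Proof of Theorem 2

Let $\Gamma_e=W_e$ for the VRJP. For the ERRW, let the $\Gamma_e$ be independent $\mathrm{Gamma}(W_e,1)$ variables. On the subgraph induced by $B(o,n)$, sample $u$ from (1) with weights $\Gamma$.

By Lemma 6(d), each variable $2\Gamma_e(\cosh\nabla_eu-1)$ is stochastically dominated by $\mathcal N^2$. Hence the laws of $(\Gamma,u)$ are tight in the product topology. Take a subsequential limit.

The probability of a given finite trajectory is a bounded continuous function of finitely many conductances. By (F1), $X$ is therefore the mixture of the random walks in the limiting conductances $c_{xy}=\Gamma_{xy}e^{u_x+u_y}$. This construction works on any connected, locally finite graph.

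Theorem 1 passes to the limit by Fatou's lemma. Hölder's inequality gives

$$
\mathbb Ec_{xy}^{1/5}\le(\mathbb E\Gamma_{xy})^{1/5}\big(\mathbb Ee^{u_x/2}\big)^{2/5}\big(\mathbb Ee^{u_y/2}\big)^{2/5},
$$

which yields the stated bound. By quadratic growth, $\sum_ec_e^{1/5}<\infty$ almost surely. Thus $\sum_ec_e<\infty$, and the chain is positive recurrent.

Put $\pi(x)=\sum_yc_{xy}$. Fix an edge $e=oy$ and let $s=\min(1/5,W_e/4)$. In finite volume, (4) and Lemma 6(a) give $\mathbb E[e^{-u_y}\mid\Gamma]\le1+1/\Gamma_e$. By Jensen's inequality and Fatou's lemma,

$$
\mathbb E\pi(o)^{-s}\le\mathbb E\big[\Gamma_e^{-s}(1+1/\Gamma_e)^s\big]<\infty.
$$

Reversibility now gives, uniformly in $n$,

$$
\mathbb P(X_n=x)\le\mathbb E\min\Big(1,\frac{\pi(x)}{\pi(o)}\Big)
\le\big(\mathbb E\pi(x)^s\big)^{1/2}\big(\mathbb E\pi(o)^{-s}\big)^{1/2}.
$$

The right side decays exponentially in $d(o,x)$. Summing over $x$ proves the tail bound. The Borel–Cantelli lemma then gives $d(o,X_n)=O(\log n)$. ∎

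### Proof of Theorem 3

Add a vertex $\mathfrak g$, joined to every vertex of $V$ with weight $h$. The horospherical representation of the model ([DSZ]; see also [PW, §2.4]) gives

$$
\langle y_iy_j\rangle_h=E_{\mathfrak g}\big[e^{u_i+u_j}\mathcal L^{-1}(i,j)\big],
$$

where $\mathcal L$ is the Laplacian of the conductances $c$ with Dirichlet condition at $\mathfrak g$. Since $\mathcal L=\operatorname{diag}(e^u)H_{VV}\operatorname{diag}(e^u)$, the integrand equals $H_{VV}^{-1}(i,j)\ge0$.

Condition on $q$ outside $S=\{i,j,\mathfrak g\}$. By (F3), the conditional expectation is the same two-point function on a triangle. Its weights are $w$ on $ij$, and $\eta_i,\eta_j\ge h$ on the edges to $\mathfrak g$.

On the triangle we split the spanning tree sum, in the manner of [DS]. Put

$$
c_i=\eta_ie^{u_i},\qquad c_j=\eta_je^{u_j},\qquad c_{ij}=we^{u_i+u_j}.
$$

Then $\Delta=c_ic_j+c_{ij}(c_i+c_j)$, and the integrand is $F=e^{u_i+u_j}c_{ij}/\Delta$. Since $e^{(u_i+u_j)/2}\le(c_i+c_j)/(2h)$,

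$$
F\sqrt\Delta\le\frac{e^{(u_i+u_j)/2}}{2h}\cdot\frac{c_{ij}(c_i+c_j)}{\sqrt\Delta}
\le\frac{e^{(u_i+u_j)/2}}{2h}\big(\sqrt{c_{ij}c_i}+\sqrt{c_{ij}c_j}\big).
$$

Insert this in (1). In the first term, discard the factor $e^{-\eta_j(\cosh u_j-1)}\le1$. What remains is the measure (1) on the path $\mathfrak g,i,j$. Under that measure, $e^{(u_i+u_j)/2}$ has mean $\mu(w)$. The second term is symmetric. Thus

$$
\langle y_iy_j\rangle_h\le h^{-1}\,\mathbb E\mu(w).
$$

By (2), adding $\mathfrak g$ multiplies the Laplace transform of $q_V$ by $\prod_xe^{-h(\sqrt{1+\lambda_x}-1)}$. In law, it therefore adds independent nonnegative inverse Gaussian variables to $q_V$.

The weight $w$ is the sum (6) over walks in $G$, so it is decreasing in $q$. By (15), $\mathbb E\mu(w)\le M_G(i,j)$. Theorem 1 completes the proof. ∎

## 8. Proof of Theorem 4

Both parts follow from one moment bound.

**Proposition 10.** Let $G$ be finite with root $o$. Suppose that, with unit conductances, every vertex has effective resistance to $o$ at most $R_*$. Consider either of the following cases:

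- all weights equal $W$, and $\rho=3R_*/W$;
- the weights are independent $\mathrm{Gamma}(W,1)$ variables with $W>2$, and $\rho=6R_*/(W-2)$.

If $\rho<1$, then

$$
Q:=\max_x\mathbb E\,E_o\big[e^{-2u_x}\big]\le\frac1{1-\rho}.
$$

*Proof.* First, $Q$ is finite. Comparison with a path from $o$ to $x$ bounds $M_{-2}(o,x)$ by $\prod_e(1+3/W_e+3/W_e^2)$, where the product runs along the path. This product is integrable in both cases.

Write $w=w(o,x)$. Lemma 6 and (4) give

$$
E_oR(o,x)=\mathbb E\big[w^{-1}+w^{-2}\big],\qquad
E_o\big[e^{-2u_x}\big]=1+3E_oR(o,x). \tag{23}
$$

Let $\vartheta$ be the deterministic unit current from $o$ to $x$ for unit conductances. Thomson's principle gives

$$
R(o,x)\le\sum_e\frac{\vartheta_e^2}{c_e},\qquad \sum_e\vartheta_e^2\le R_*.
$$

For constant weights, Cauchy–Schwarz gives $E_o[1/c_e]\le Q/W$. Hence $Q\le1+\rho Q$, as required.

For Gamma weights, fix $e=ij$ and condition on all other weights. Let $\chi(t)=E_o[e^{-u_i-u_j}]$ when $e$ has weight $t$. Change the root to $i$ and write $w(i,j)=t+w'$. Then (4) gives

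$$
\chi(t)=\mathbb E\,\frac{(f_i(o)+Zf_j(o))^3}Z
=\mathbb E\Big[(f_i(o)+f_j(o))^3+\frac{f_i(o)^3+f_j(o)^3}{t+w'}\Big].
$$

So $\chi$ is convex and decreasing, while $t\chi(t)$ is increasing. It follows that $\chi(t)\le(1+W/t)\chi(W)$. For $\Gamma\sim\mathrm{Gamma}(W,1)$, Jensen's inequality now gives

$$
\mathbb E\,\frac{\chi(\Gamma)}\Gamma
\le\chi(W)\,\mathbb E\big[\Gamma^{-1}+W\Gamma^{-2}\big]
=\frac{2\chi(W)}{W-2}\le\frac{2\,\mathbb E\chi(\Gamma)}{W-2}.
$$

Averaging over the other weights yields $\mathbb EE_o[1/c_e]\le2Q/(W-2)$. Again $Q\le1+\rho Q$. ∎

**Proof of Theorem 4(a).** The upper bound is Theorem 1.

For the lower bound, recall that unit-conductance resistances in $\{0,\dots,n\}^2$ are at most $C_2\log(n+1)$, for an absolute constant $C_2$. Choose $n+1=\lfloor e^{W/(6C_2)}\rfloor$. Proposition 10 applies in this square with $\rho\le1/2$. By Jensen's inequality,

$$
M(0,(n,n))\ge\big(E_0e^{-2u_{(n,n)}}\big)^{-1/4}\ge2^{-1/4}.
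$$

Place $k$ such squares along the diagonal, meeting at corners. By (8) and subgraph monotonicity, $M_\infty((kn,kn))\ge2^{-k/4}$. Hence $\xi(W)\ge8n/\log2$, which is at least $e^{cW}$ for large $W$. ∎

**Proof of Theorem 4(b).** Start the walk at $o$, and contract the complement of $B(o,n)$ to a vertex $\partial_n$. By Rayleigh monotonicity, all unit-conductance resistances to $\partial_n$ are at most $R_*$.

Apply Proposition 10 with root $\partial_n$. By (23), the mean of $R(o,\partial_n)$ is bounded uniformly in $n$. The first identity in (23) is symmetric in the two vertices, so the same bound holds with root $o$.

With root $o$, we also have $\mathbb E\pi(o)=W\deg(o)$. Hence the variables $Y_n=\pi(o)R(o,\partial_n)$ are tight.

By (F1), the probability of at least $k$ returns to $o$ before leaving $B(o,n)$ is $\mathbb E(1-1/Y_n)^k$. By tightness, this tends to $0$ as $k\to\infty$, uniformly in $n$. So the walk returns to $o$ only finitely often, almost surely. By Section 7 it is a mixture of irreducible Markov chains, so it visits every vertex only finitely often. ∎
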